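\documentclass{article}
\usepackage[totalwidth=14.5cm,totalheight=23.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{\mathrm d}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cov}{\operatorname{covol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}

\title{The Minkowski problem in cosmological space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
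\maketitle

\begin{abstract}
Bonsante and Fillastre solved the Minkowski problem in flat space-times with compact hyperbolic Cauchy surface. We show that flatness can be replaced by the strong energy condition.

Consider a future complete, spatially compact space-time which satisfies this condition, starts from a big bang and does not become static. Horofunctions at time-like infinity play the role of normal directions. We prove that a measure on the space of horofunctions is an area measure of a horoconvex set if and only if its mass is less than the supremum of the areas of Cauchy surfaces, and that this set is unique. No symmetry, smallness or sectional curvature bound is assumed. The main point is that the covolume is still convex.

For asymptotically Milne space-times, which include the vacuum solutions of Andersson and Moncrief, the space of horofunctions is the underlying hyperbolic manifold. There we also solve the regular problem for large mass, and obtain a foliation of the far future by hypersurfaces of constant generalized Gauss--Kronecker curvature.
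\end{abstract}

\tableofcontents

\section{Introduction}

Minkowski's theorem recovers a convex body from the distribution of its boundary area among the normal directions. The purpose of this paper is to prove such a theorem in the curved space-times of general relativity.

Let us first describe the flat case. Let $\Gamma$ be a torsion-free uniform lattice of $\operatorname{SO}^+(d,1)$ and $\Gamma_\tau$ an affine deformation of it. The group $\Gamma_\tau$ preserves a maximal future convex domain $\Omega_\tau$ of Minkowski space, and $M_\tau=\operatorname{int}\Omega_\tau/\Gamma_\tau$ is a flat space-time with compact Cauchy surfaces \cite{Bon05}. The Gauss map of an invariant future convex set pushes its boundary area to a measure on $\HH^d/\Gamma$. F.~Bonsante and F.~Fillastre \cite{BF17} proved that every finite measure comes from exactly one such set. The smooth problem had been solved by V.~Oliker and U.~Simon for $\tau=0$ \cite{OS83}, and by T.~Barbot, F.~B\'eguin and A.~Zeghib for $d=2$ \cite{BBZ11}.

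The theory has since been extended to general regular domains in dimension $2+1$ \cite{BSS19} and to affine deformations of divisible cones \cite{Abl26}. There are also versions in hyperbolic geometry, with a Gauss map taking values in the boundary at infinity \cite{Lab91,LX22}. In all these works the ambient space is locally homogeneous. The proof in \cite{BF17} relies on Minkowski addition, on convex fundamental domains and on the comparison principle for the Monge--Amp\`ere equation, and none of these is available once the metric is perturbed. To our knowledge no such result was known even for vacuum perturbations of the Milne space-time $M_0$.

We will see that the only curvature property needed is a sign for the Ricci tensor. We call a smooth connected space-time $(M,g)$ of dimension $d+1\geq2$ \emph{admissible} if:
\begin{itemize}
\item it is globally hyperbolic with compact Cauchy surfaces, and future time-like geodesically complete;
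\item it satisfies the \emph{strong energy condition}: $\operatorname{Ric}(v,v)\geq0$ for time-like $v$;
\item it has \emph{finite age}: time-like curves in the past of a Cauchy surface have bounded length;
\item it is not \emph{eventually static}: no Cauchy surface $Z$ has a future isometric to a product $([0,\infty)\times Z,-\dd t^2+g_Z)$.
\end{itemize}
By Hawking's singularity theorem, the age is finite as soon as one Cauchy surface has positive mean curvature. We say that $M$ has a \emph{big bang} if for every $\epsilon>0$ there is a Cauchy surface in whose past all achronal hypersurfaces have area less than $\epsilon$. We denote by $A_\infty\in(0,+\infty]$ the supremum of the areas of the Cauchy surfaces of $M$.

Let $\delta$ be the Lorentzian distance and $T$ the signed distance from a fixed smooth space-like Cauchy surface $\Sigma$. Following Gromov's construction for metric spaces, a \emph{horofunction} is a limit of the functions
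\[
b_q=T(q)-\delta(\cdot,q)\qquad\text{as }T(q)\to+\infty~.
\]
Horofunctions form a compact metrizable space $\I$, and we write $b_\xi$ for the function corresponding to $\xi\in\I$. Another choice of $\Sigma$ only changes them by constants. Let $\F$ be the convex cone of bounded upper semi-continuous functions on $\I$. A \emph{horoconvex set} is a set of the form
\[
K_h=\{x\in M\mid b_\xi(x)\geq h(\xi)\ \ \forall\xi\in\I\}~,\qquad h\in\F~.
\]
This notion has an intrinsic meaning. Call a Cauchy surface $S$ \emph{caustic-free} if each of its points is the origin of a future complete time-like geodesic which realizes the distance from $S$ for all time. Then $J^+(S)$ is horoconvex exactly when $S$ is caustic-free (Proposition~\ref{prop:intrinsic}).

The \emph{Gauss map} $\G$ of a horoconvex set $K$ sends $x\in\partial K$ to the set of $\xi$ such that $b_\xi|_K$ is minimal at $x$. If $\G$ is single-valued almost everywhere, the \emph{area measure} of $K$ is the image under $\G$ of the area of $\partial K$. In general we allow the area at $x$ to be shared among the points of $\G(x)$ (Definition~\ref{def:area}), so that $K$ may have several area measures. For $M=M_\tau$ one finds $\I=\HH^d/\Gamma$, and all these notions reduce to those of \cite{BF17}.

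\subsection{Main results}

All measures below are non-negative Borel measures.

\begin{theorem}\label{thm:main}
Let $M$ be an admissible space-time with a big bang. A measure $\mu$ on $\I$ is an area measure of a horoconvex set if and only if $\mu(\I)<A_\infty$. The horoconvex set is then unique.
\end{theorem}

The solution minimizes $\cov(h)-\int h\,\dd\mu$, where $\cov(h)=\vol(M\setminus K_h)$ is the \emph{covolume}. This variational scheme is that of \cite{BF17}, which follows Alexandrov and Carlier \cite{Car04}. It works in a curved space-time because of the next statement.

\begin{theorem}\label{thm:convex}
Let $M$ be an admissible space-time.
\begin{enumerate}
\item The covolume is a finite convex function on $\F$.
\item If horoconvex sets $K,K'$ have area measures $\mu\leq\mu'$, then $K'\subset K$.
\end{enumerate}
\end{theorem}

For $M=M_\tau$ we recover Theorems~1.1 and~1.2 of \cite{BF17}. For the Einstein--de~Sitter universe over a flat torus, $\I$ is the torus and every finite measure is realized. Without the energy condition uniqueness fails. These examples are discussed in Section~\ref{sec:examples}.

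\subsubsection{Cauchy surfaces}

Already in the flat case, the solution may reach the initial singularity when $\mu$ is smooth and positive \cite[Section~3.7]{BF17}. We say that $M$ has \emph{no horizon} if the past of every future inextensible time-like geodesic is all of $M$. In this case solutions of large mass stay away from the singularity, and no big bang is needed.

\begin{theorem}\label{thm:cauchy}
Let $M$ be an admissible space-time with no horizon. There is $c_0<A_\infty$ such that every measure $\mu$ on $\I$ with $c_0<\mu(\I)<A_\infty$ is an area measure of a unique horoconvex set, and this set is bounded by a Cauchy surface.
\end{theorem}

\subsubsection{Asymptotically Milne space-times and regular Minkowski problem}

Let $(Y,g_Y)=\HH^d/\Gamma$, $d\geq2$. The Milne space-time $M_0$ is $\R\times Y$ with the metric $e^{2\sigma}(-\dd\sigma^2+g_Y)$. A globally hyperbolic space-time is \emph{asymptotically Milne} if the future of some Cauchy surface is $[0,\infty)\times Y$ and, for some $\alpha_0>0$,
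\begin{equation}\label{eq:milne}
e^{-2\sigma}g=-\dd\sigma^2+g_Y+O(e^{-\alpha_0\sigma})\quad\text{together with five derivatives.}
\end{equation}
Every future inextensible time-like geodesic then has a \emph{limit position} in $Y$.

L.~Andersson and V.~Moncrief \cite{AM11} proved that, for $d\geq3$, vacuum data of constant mean curvature which are close to those of $M_0$ have a future complete development. Its rescaled metric, second fundamental form, lapse and shift converge exponentially in $\sigma$ to those of $M_0$, in Sobolev norms. If the Sobolev index is large, \eqref{eq:milne} follows, the time derivatives being controlled by the evolution and gauge equations.

\begin{theorem}\label{thm:milne}
Let $M$ be asymptotically Milne and satisfy the strong energy condition.
\begin{enumerate}
\item The space $\I$ is homeomorphic to $Y$. The Gauss map of a horoconvex set is single-valued almost everywhere, and gives the limit position of the normal geodesic.
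\item There is $c_0<\infty$ such that every finite measure on $Y$ of mass greater than $c_0$ is the area measure of exactly one caustic-free Cauchy surface.
\item Let $f$ be a smooth positive function on $Y$. For $s$ large, the Cauchy surface $S_s$ with area measure $e^{ds}f\,\dd V_Y$ is space-like of class $C^4$, and its Gauss map is a diffeomorphism. These surfaces foliate the future of a Cauchy surface.
\end{enumerate}
\end{theorem}

For $f=1$ the Gauss map of $S_s$ has constant Jacobian. In a flat space-time this Jacobian is the Gauss--Kronecker curvature, so the last item is a late-time analogue, for solutions of Einstein's equations, of the foliation of \cite{BBZ11}. Outside this setting we only obtain Lipschitz solutions.

\subsection{Outline of the paper}

Section~\ref{sec:2} introduces calibrated functions, which are limits of distance functions, and then horoconvex sets and their area measures. The analysis of calibrated functions follows the theory of Lorentzian Busemann functions and horospheres \cite{Esc88,GV14,BGMOS24,Bra24}. The closest work is that of E.~Minguzzi \cite{Min26a,Min26b} on the Busemann function of a Cauchy surface. For that function he proves the regularity and the sign of the divergence contained in Lemmas~\ref{lem:reg} and~\ref{lem:div}. He also obtains a balance law, the monotonicity of areas, local staticity in the equality case, and the fact that a horizon forces the limit area to be infinite, an idea that we use in Corollary~\ref{cor:area}. We need these facts for a larger class of functions, so proofs are included. A different time-like boundary, for non-positively curved spaces, is studied in \cite{BCP26}.

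Section~\ref{sec:3} is the core of the paper. We estimate the volume between two horoconvex hypersurfaces from both sides (Proposition~\ref{prop:key}), and show that the two bounds never agree (Proposition~\ref{prop:strict}). In \cite{BF17} an estimate of this kind is deduced from the convexity of the covolume. Here it comes from the Raychaudhuri equation, and convexity, uniqueness and existence are deduced from it.

Section~\ref{sec:4} treats asymptotically Milne space-times, using a lemma on geodesics proved in the appendix.

\subsection{Notations}

\begin{center}
\begin{tabular}{|l|l||l|l|}
\hline
$\delta$ & Lorentzian distance & $\I$ & space of horofunctions $b_\xi$\\
$T$ & signed distance from $\Sigma$ & $K_h$ & horoconvex set defined by $h$\\
$D$ & a bound for $-T$ & $h_K$ & support function of $K$\\
$\dd V$, $\dd A$ & volume and area & $u_h$ & $\min_\xi(b_\xi-h(\xi))$\\
$u_\pm$ & $\max(\pm u,0)$ & $X_u$ & $-\nabla u$\\
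\hline
\end{tabular}
\end{center}

\section{Area measure of horoconvex sets}\label{sec:2}

In Sections~\ref{sec:2} and~\ref{sec:3}, $M$ is admissible. The signature is $(-,+,\dots,+)$.

\subsection{Background on space-times}

We refer to \cite{BEE96} for causality theory. The distance $\delta(x,y)$ is zero unless $y\in I^+(x)$. It is finite, continuous, and realized by geodesics. A \emph{future set} is a closed set $F$ with $J^+(F)=F$. Its boundary is an achronal Lipschitz hypersurface, so the induced metric is defined almost everywhere and gives a measure $\dd A$ on it. Cauchy surfaces are such boundaries.

Fix a smooth function $\vartheta:M\to\R$, onto and increasing to the future, whose gradient is time-like and whose level sets are Cauchy surfaces \cite{BS05}. We take $\Sigma=\{\vartheta=0\}$, and we will use the cut-off functions $\chi_n=\min(1,(\vartheta+n)_+)$. The function $T$ equals $\delta(\Sigma,\cdot)$ on $J^+(\Sigma)$ and $-\delta(\cdot,\Sigma)$ on $J^-(\Sigma)$. It has the following properties.
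\begin{itemize}
\item $T(y)\geq T(x)+\delta(x,y)$ if $y\in J^+(x)$, and $T\geq-D$ for some constant $D>0$.
\item The set $\{T\leq t\}\cap\operatorname{supp}\chi_n$ is compact, because $\{0\leq T\leq t\}$ is covered by the normal geodesics of length $t$ from $\Sigma$. Hence $T\to+\infty$ along every future inextensible causal curve.
\item The set $\{T\leq t\}$ has finite volume. Indeed $J^-(\Sigma)$ is covered by maximizing normal geodesics of length at most $D$, along which the strong energy condition bounds the Jacobian of the exponential map \cite{TG13}.
\end{itemize}

\subsection{Calibrated functions}

\begin{definition}
A continuous function $u:M\to(-\infty,+\infty]$ with $\dom u=\{u<+\infty\}\neq\emptyset$ is \emph{calibrated} if $u\geq T-k$ for some constant $k$, and:
\begin{enumerate}
\item $u(y)\geq u(x)+\delta(x,y)$ whenever $y\in J^+(x)$;
\item each $x\in\dom u$ is the origin of a \emph{ray} of $u$, that is, a future unit speed time-like geodesic $c:[0,\infty)\to M$ with $u(c(s))=u(x)+s$.
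\end{enumerate}
\end{definition}

Rays are maximizing, and $\{u=t\}$ is the boundary of the future set $\{u\geq t\}$. We write $u_n\to u$ if $\min(u_n,t)\to\min(u,t)$ locally uniformly for each $t$. For sequences of calibrated functions, $k$ is required to be independent of $n$.

\begin{lemma}\label{lem:reg}
Let $u$ be calibrated and $C\subset M$ compact. The initial velocities of the rays from $C\cap\{u\leq t\}$ lie in a compact set which depends only on $C,t,k$. The function $\min(u,t)$ is locally Lipschitz and semi-concave, with local constants depending only on $t,k$. Where $u$ is differentiable, the ray is unique and has initial velocity $X_u=-\nabla u$.

The same bounds hold for $b_q$ if $T(q)\geq t+1$, with the maximizing geodesics to $q$ in place of rays.
\end{lemma}

\begin{proof}
Such a ray $c$ satisfies $T\leq t+k+1$ on $c([0,1])$. If the initial velocities were unbounded, these segments would subconverge, after affine reparameterization, to a future inextensible light-like geodesic on which $T$ is bounded. This is impossible.

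Hence, for a uniform $\epsilon>0$, the length $l(y)$ of the short geodesic from $y$ to $c(\epsilon)$ is smooth, with uniform $C^2$ bounds, on a uniform neighborhood of $x=c(0)$. There we have
\begin{equation}\label{eq:support}
u(y)\leq u(x)+\epsilon-l(y)~,
\end{equation}
with equality at $x$, and $\nabla l(x)=\dot c(0)$. So $\min(u,t)$ has uniformly $C^2$ upper support functions at every point, and the assertions follow. The proof for $b_q$ is the same, since $b_q\geq T$ on $J^-(q)$.
\end{proof}

\begin{lemma}\label{lem:vague}
Let $u_n\to u$ be calibrated functions, and let $\psi$ be continuous with compact support. Then
\[
\int_{\{u_n=0\}}\psi\,\dd A\to\int_{\{u=0\}}\psi\,\dd A~,\qquad
\int_{\dom u}\psi\,\dd V=\int_\R\int_{\{u=t\}}\psi\,\dd A\,\dd t~.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:support}, if a level set has a tangent plane at $x$, then every ray from $x$ is normal to it. Take local coordinates in which $\partial_0$ is future time-like. The level sets are graphs of uniformly Lipschitz functions, which converge uniformly. Over almost every point all these graphs have tangent planes. Their normals converge there, because the rays of $u_n$ subconverge to rays of $u$. The first formula follows by dominated convergence. The second is the change of variables $x^0\mapsto u$, together with $g(\nabla u,\nabla u)=-1$.
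\end{proof}

\begin{lemma}\label{lem:div}
Let $u$ be calibrated and $X=X_u$. Then $\dv X$ is a non-negative Radon measure on $\dom u$. If it vanishes on an open set $U$, then $u$ is smooth and $X$ is parallel on $U$, and the curvature operator $R_c=R(\cdot,\dot c)\dot c$ vanishes along every ray $c$ starting in $U$.
\end{lemma}

\begin{proof}
By semi-concavity, $X$ has locally bounded variation, and $B=-\Hess u$ is a measure with values in symmetric forms, whose singular part is non-negative. Apply the chain rule \cite[Theorem~3.96]{AFP00} to $g(X,X)=-1$. It gives $B(X^*,\cdot)=0$, where $X^*$ is the approximate limit of $X$, or the mean of the two traces at a jump point. The vector $X^*$ is time-like, so $\dv X=\operatorname{tr}B$ can be computed on its space-like orthogonal. Thus the singular part of $\dv X$ is non-negative, and vanishes only where that of $B$ does.

At almost every $x$, the function $u$ is twice differentiable and $B(x)$ annihilates $X$. Let $c$ be the ray from $x$. As $c$ is maximizing on $[0,\infty)$, the function $\delta(\cdot,c(s))$ is smooth near $c(r)$ for $0\leq r<s$. Let $B_s(r)$ be its Hessian on $\dot c(r)^\perp$ and $\theta_s=\operatorname{tr}B_s$. We have
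\begin{equation}\label{eq:riccati}
B_s'+B_s^2+R_c=0~,\qquad \theta_s'\leq-|B_s|^2\leq-\theta_s^2/d~.
\end{equation}
Since $\theta_s$ is finite on $[0,s)$, this forces $\theta_s(r)\geq-d/(s-r)$. The function $u(x)+s-\delta(\cdot,c(s))$ touches $u$ from above at $x$, so $B(x)\geq B_s(0)$. Letting $s\to\infty$ gives $\operatorname{tr}B(x)\geq0$.

Suppose that $\dv X=0$ on $U$, and take $x\in U$ as above. Then $\theta_s(0)\leq0$, so $\int_0^r|B_s|^2\leq d/(s-r)$. Letting $s\to\infty$ in \eqref{eq:riccati}, in the sense of distributions, we get $R_c=0$. It follows that $B_s(0)=-\mathrm{Id}/s$. So $B(x)$ is non-negative and traceless, hence zero. As there is no singular part, $\Hess u=0$ on $U$. The vanishing of $R_c$ extends to all rays from $U$ by continuity.
\end{proof}

\subsection{Horoconvex sets and support functions}

By Lemma~\ref{lem:reg} and the Arzel\`a--Ascoli theorem, every sequence $b_{q_n}$ with $T(q_n)\to\infty$ subconverges. The limits form the compact metrizable space $\I$, and $(\xi,x)\mapsto b_\xi(x)\in(-\infty,+\infty]$ is continuous. Each $b_\xi$ is calibrated, rays being obtained as limits of maximizing geodesics to $q_n$. Moreover $b_\xi\geq T$ and $\min_\Sigma b_\xi=0$. Along a ray from a minimum point on $\Sigma$ we therefore have $b_\xi=T$.

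For $h\in\F$ put
\[
u_h=\min_{\xi\in\I}\,(b_\xi-h(\xi))~.
\]
The minimum is attained by semi-continuity. If it is attained at $\xi$ for the point $x$, then a ray of $b_\xi$ from $x$ is a ray of $u_h$. So $u_h$ is calibrated, $K_h=\{u_h\geq0\}$ and $\partial K_h=\{u_h=0\}$. All the functions $u_h$ have the same domain, on which $|u_h-u_{h'}|\leq\|h-h'\|_\infty$. Note that $K_h\supset\{T\geq\sup h\}$.

Let $K$ be any future set which contains a Cauchy surface, and hence some set $\{T\geq t\}$ with $t>0$. Its \emph{support function} is
\[
h_K(\xi)=\inf_Kb_\xi\in[-D,t]~.
\]
It belongs to $\F$, and $K$ is horoconvex if and only if $K=K_{h_K}$. If $K=K_h$, then $h\leq h_K$.

\begin{proposition}\label{prop:intrinsic}
A future set $K$ containing a Cauchy surface is horoconvex if and only if each $x\in\partial K$ is the origin of a future unit speed time-like geodesic $c$ with $\delta(K,c(s))=s$ for all $s\geq0$.
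\end{proposition}

\begin{proof}
If $K=K_h$, take a ray of $u_h$. Conversely, let $c$ be such a geodesic from $x$. The function $b_{c(s)}$ attains its minimum over $K$ at $x$. This minimum is at most $t$, because $s=\delta(K,c(s))\geq T(c(s))-t$. Passing to a limit, we find $\xi$ with $b_\xi(x)=h_K(\xi)$. Any $z\notin K$ lies in $I^-(x)$ for some $x\in\partial K$, and then $b_\xi(z)<h_K(\xi)$. So $K=K_{h_K}$.
\end{proof}

\subsection{Area measures}

For $K$ horoconvex, let
\[
N_K=\{(x,\xi)\in\partial K\times\I\mid b_\xi(x)=h_K(\xi)\}
\]
be the graph of its Gauss map. It is closed. The following definition is modeled on Kantorovich's transport plans.

\begin{definition}\label{def:area}
A measure $\mu$ on $\I$ is an \emph{area measure} of $K$ if some measure on $N_K$ has marginals $\dd A$ and $\mu$.
\end{definition}

The area measures of $K$ form a convex set. They all have mass $\Area(\partial K)$, which is finite by Corollary~\ref{cor:area} below. If $K=K_h$, the pairs $(x,\xi)\in\partial K\times\I$ with $b_\xi(x)=h(\xi)$ form a closed subset of $N_K$ which projects onto $\partial K$, so it has a Borel section $x\mapsto\xi(x)$. The image of $\dd A$ under such a section is an area measure of $K$, which we call \emph{adapted to $h$}.

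\begin{lemma}\label{lem:closed}
Let $h_n\to h$ uniformly in $\F$, and let $\mu_n$ be an area measure of $K_{h_n}$. Assume that $M$ has a big bang, or that $K_h\cap\Sigma=\emptyset$. Then $\mu_n$ subconverges weakly to an area measure of $K_h$. In particular the set of area measures of $K_h$ is weakly compact.
\end{lemma}

\begin{proof}
The boundaries $\partial K_{h_n}$ lie in a fixed set $\{T\leq t\}$. In the second case they also lie in $J^+(\Sigma)$ for $n$ large. In both cases, the measures $\dd A$ on $\partial K_{h_n}$ are thus uniformly small outside a compact set. By Lemma~\ref{lem:vague}, the corresponding measures on $N_{K_{h_n}}$ subconverge to a measure on $M\times\I$ whose first marginal is the area of $\partial K_h$, and whose second marginal is the limit of $\mu_n$.

A point $(x,\xi)$ of its support is a limit of points $(x_n,\xi_n)\in N_{K_{h_n}}$. If $u_h(y)>0$, then $y\in K_{h_n}$ for $n$ large, so $b_{\xi_n}(x_n)\leq b_{\xi_n}(y)$. Hence $b_\xi(x)\leq b_\xi(y)$. Such points $y$ are dense in $K_h$, so $(x,\xi)\in N_{K_h}$.
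\end{proof}

\section{The Minkowski problem}\label{sec:3}

\subsection{Area and total area}

\begin{lemma}\label{lem:flux}
Let $u$ be calibrated and $F$ a future set. Let $f$ be a non-increasing Lipschitz function on $\R$ which vanishes near $+\infty$. Then
\[
\int_{\partial F}f(u)\,\dd A\leq-\int_Ff'(u)\,\dd V~.
\]
\end{lemma}

\begin{proof}
The function $\psi=\chi_nf(u)$ is Lipschitz with compact support in $\dom u$. Cover its support by finitely many charts in which $\dd V$ is the Lebesgue measure. Mollify $X=X_u$ in each chart, and glue by a partition of unity. We get uniformly bounded smooth fields $X_\epsilon$ converging to $X$ in $L^1$. By Lemma~\ref{lem:div}, the negative part of $\dv X_\epsilon$ comes only from the derivatives of the partition of unity, and these terms have a sum which tends to $0$ in $L^1$.

The future vectors $v$ with $g(v,v)\leq-1$ form a convex set. So $X_\epsilon$ is future directed and $g(X_\epsilon,X_\epsilon)\leq-1+o(1)$ uniformly. By the reversed Cauchy--Schwarz inequality, its flux density through $\partial F$ is at least $(1-o(1))\dd A$. The divergence theorem on $F$ gives
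\[
(1-o(1))\int_{\partial F}\psi\,\dd A\leq-\int_F\big(\dd\psi(X_\epsilon)+\psi\dv X_\epsilon\big)\dd V\leq-\int_F\dd\psi(X)\,\dd V+o(1)~.
\]
Finally $-\dd\psi(X)\leq-\chi_nf'(u)$, because $\dd\chi_n(X)\geq0$ and $\dd u(X)=1$. Let $\epsilon\to0$ and then $n\to\infty$.
\end{proof}

Nothing is required at the initial singularity, since the flux coming from it has the favorable sign. The same is true in our main estimate.

\begin{proposition}\label{prop:key}
Let $u,v$ be calibrated functions with the same domain, and let $U=\{u<0<v\}$. Then
\begin{equation}\label{eq:key}
\int_{\{v=0\}}u_-\,\dd A\ \leq\ \vol(U)\ \leq\ \int_U\dd v(X_u)\,\dd V+\int_Uv\,\dv X_u\ \leq\ \int_{\{u=0\}}v_+\,\dd A~.
\end{equation}
\end{proposition}

\begin{proof}
The first inequality is Lemma~\ref{lem:flux} with $F=\{v\geq0\}$ and $f(t)=t_-$. The second follows from Lemma~\ref{lem:div} and from $\dd v(X_u)=-g(X_v,X_u)\geq1$.

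For the third, put $\zeta_\epsilon=\min(1,u_-/\epsilon)$, and test the measure $\dv X_u$ against the compactly supported Lipschitz function $\chi_n\zeta_\epsilon v_+$. As $\dd\chi_n(X_u)\geq0$, we obtain
\[
\int_U\chi_n\zeta_\epsilon\big(\dd v(X_u)\,\dd V+v\dv X_u\big)\leq\frac1\epsilon\int_{\{-\epsilon<u<0\}}\chi_nv_+\,\dd V~.
\]
By Lemma~\ref{lem:vague}, the right-hand side tends to $\int_{\{u=0\}}\chi_nv_+\dd A$ as $\epsilon\to0$. We conclude by monotone convergence.
\end{proof}

\begin{corollary}\label{cor:area}
Let $u$ be calibrated and $a(t)=\Area\{u=t\}$.
\begin{enumerate}
\item The function $a$ is finite and non-decreasing, and $(t-s)a(s)\leq\vol\{s<u<t\}\leq(t-s)a(t)$ for $s<t$.
\item If $F$ is a future set and $s<t$, then $\Area(\partial F\cap\{u\leq s\})\leq a(t)$.
\item $a(t)\to A_\infty$ as $t\to+\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first item apply \eqref{eq:key} to $u-t$ and $u-s$, and recall that $\{u<t\}\subset\{T\leq t+k\}$ has finite volume. For the second, apply Lemma~\ref{lem:flux} to the function $f$ which decreases linearly from $1$ to $0$ on $[s,t]$ and is constant on either side.

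The part of $\{u=t\}$ in $\{\vartheta>-n\}$ is contained in the boundary of $\{u\geq t\}\cap\{\vartheta\geq-n\}$, which is a Cauchy surface. So $a(t)\leq A_\infty$. It remains to show that if $a\leq A<\infty$, then $A_\infty\leq A$. By the second item, it is enough to prove that $u$ is then finite everywhere.

Let $Q=\{|\vartheta|\leq n\}$, with $n$ so large that the interior of $Q$ meets $\dom u$. Test $\dv X_u\geq0$ against the product of $\min(2n,(\vartheta+n)_+)$ and $\min(1,(t+1-u)_+)$. This gives
\[
\int_{Q\cap\{u<t\}}\dd\vartheta(X_u)\,\dd V\leq2n\vol\{t<u<t+1\}\leq2nA~.
\]
On the compact set $Q$, $\dd\vartheta$ dominates a Riemannian norm on future causal vectors. So the gradients of $\min(u,t)$ are bounded in $L^1(Q)$, independently of $t$. These functions are uniformly bounded on some open subset of the connected set $Q$. By the Poincar\'e inequality they are bounded in $L^1(Q)$, so $u$ is finite almost everywhere. As $\{u=+\infty\}$ contains the future of each of its points, it is empty.
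\end{proof}

\subsection{The equality case}

\begin{proposition}\label{prop:strict}
In Proposition~\ref{prop:key}, if $U\neq\emptyset$ then
\[
\int_{\{v=0\}}u_-\,\dd A<\int_{\{u=0\}}v_+\,\dd A~.
\]
\end{proposition}

\begin{proof}
Otherwise all the terms of \eqref{eq:key} are equal to the finite number $\vol(U)$. We will show that $M$ is eventually static.

We have $X_u=X_v$ almost everywhere on $U$, and $\dv X_u=0$ on $U$. By Lemma~\ref{lem:div}, $X=X_u$ is parallel on $U$. On each component $U_i$ of $U$, the difference $v-u$ is a constant $c_i>0$. So $U_i$ is open and closed in $\{0<v<c_i\}$. For $0<s<c_i$, the hypersurface $L_{i,s}=U_i\cap\{v=s\}$ is totally geodesic. The integral curves of $X$ are rays, so the flow $\varphi$ of $X$ embeds $L_{i,s}$ isometrically into $L_{i,s'}$ when $s<s'<c_i$.

\medskip
\emph{Fact 1: these embeddings have dense image.}
Each point of $\{v=0,\ u<0\}$ has a neighborhood whose intersection with $\{v>0\}$ is a connected subset of $U$. This divides $\{v=0,\ u<0\}$ into relatively open sets $Z_i$, one for each $U_i$, and $u=-c_i$ on $Z_i$. By Lemma~\ref{lem:vague},
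\[
\Area(Z_i)\leq\liminf_{r\to0}\Area(L_{i,r})\leq\Area(L_{i,s})~.
\]
Integrating in $s$ gives $c_i\Area(Z_i)\leq\vol(U_i)$. The sum of these inequalities is the first inequality of \eqref{eq:key}, so each of them is an equality. Hence $\Area(L_{i,s})$ is finite, positive and independent of $s$. The fact follows.

\medskip
Fix $i$, and write $c=c_i$ and $L=L_{i,c/2}$.

\emph{Fact 2: $L$ is a complete Riemannian manifold.}
Let $p\in L_{i,c/4}$, $y=\varphi_{c/4}(p)\in L$ and $q=\varphi_{c/4}(y)$. Let $\beta$ be the time-like geodesic from $p$ with velocity $X+e/2$, where $e$ is a unit vector orthogonal to $X$. As long as $\beta(r)$ is defined and $r\leq c/4$, it lies in $U_i$ and $v(\beta(r))=c/4+r$. Its projection $\bar\beta(r)=\varphi_{c/4-r}(\beta(r))$ is a geodesic of $L$ from $y$ with speed $1/2$. The time-like curve $t\mapsto\varphi_t(\bar\beta(r-t))$ joins $\bar\beta(r)$ to $\varphi_r(y)\in J^-(q)$.

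So $\beta$ stays in the compact set $J^+(p)\cap J^-(q)$, and must be defined on all of $[0,c/4]$. Thus the exponential map of $L$ at $y$ is defined on the closed ball of radius $c/8$. By Fact~1 this holds for a dense set of points $y$, and completeness follows.

\medskip
Let $\Psi:L\times[0,\infty)\to M$ be the normal exponential map, whose time lines are rays of $v$. Since $L$ is totally geodesic and the curvature operator vanishes along these rays, $\Psi$ is a local isometry for the product metric. We have
\[
v(\Psi(y,s))=c/2+s~,\qquad T(\Psi(y,s))\geq s-D~.
\]
Every compact future causal curve starting on $L$ can be lifted by $\Psi$. Indeed, along a partial lift $s$ is bounded by the second formula, and the projection to $L$ has length at most $s$. By Fact~2 the lift remains in a compact set. Therefore $I^+(L)=\Psi(L\times(0,\infty))$, and $v$ is smooth with parallel gradient on this set.

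Let $Z=\Psi(L\times\{D+1\})$. It is the intersection of $I^+(L)$ with a level set of $v$, hence a smooth achronal space-like hypersurface. The function $T$ is positive and bounded on $Z$, so $Z$ is relatively compact. If $\Psi(y_n,D+1)\to z$, then the velocities of the rays at these points subconverge by Lemma~\ref{lem:reg}. So $\Psi(y_n,D+1-\epsilon)\in I^-(z)$ for some $\epsilon>0$ and some $n$, and $z\in Z$. Thus $Z$ is compact.

A compact achronal space-like hypersurface without boundary in a globally hyperbolic space-time is a Cauchy surface \cite{BILY78}. The flow of $-\nabla v$ is an isometry from the product $[0,\infty)\times Z$ onto $J^+(Z)$. This contradicts admissibility.
\end{proof}

\subsection{The covolume}

Since $M\setminus K_h\subset\{T\leq\sup h\}$, the covolume is finite. Adapted area measures are subgradients of it.

\begin{lemma}\label{lem:subgradient}
Let $h,h'\in\F$, and let $\mu'$ be an area measure adapted to $h'$. Then
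\[
\cov(h)-\cov(h')\geq\int(h-h')\,\dd\mu'~.
\]
\end{lemma}

\begin{proof}
Let $u=u_h$ and $v=u_{h'}$. Level sets have zero volume. Using \eqref{eq:key} for $(u,v)$ and for $(v,u)$, we get
\begin{align*}
\cov(h)-\cov(h')&=\vol\{u<0<v\}-\vol\{v<0<u\}\\
&\geq\int_{\{v=0\}}(u_--u_+)\,\dd A=-\int_{\{v=0\}}u\,\dd A~.
\end{align*}
If $b_\xi(x)=h'(\xi)$, then $-u(x)\geq h(\xi)-h'(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
A function which has a subgradient at every point is convex. This proves the first item.

For the second, let $h,h'$ be the support functions of $K,K'$, and put $u=u_h$, $v=u_{h'}$. If $(x,\xi)\in N_K$, then $v(x)\leq h(\xi)-h'(\xi)$. If $(x,\xi)\in N_{K'}$, then $-u(x)\geq h(\xi)-h'(\xi)$. Therefore
\[
\int_{\partial K}v_+\,\dd A\leq\int(h-h')_+\,\dd\mu\leq\int(h-h')_+\,\dd\mu'\leq\int_{\partial K'}u_-\,\dd A~.
\]
By Proposition~\ref{prop:strict} the set $\{u<0<v\}$ is empty. So $K$ contains $\{v>0\}$, and hence its closure $K'$.
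\end{proof}

\subsection{Proof of the existence theorems}

Fix a measure $\mu$ on $\I$ with $\mu(\I)<A_\infty$, and consider on $\F$ the functional
\[
L_\mu(h)=\cov(h)-\int h\,\dd\mu~.
\]

\begin{lemma}\label{lem:min}
$L_\mu$ has a minimum on $\F$.
\end{lemma}

\begin{proof}
Choose $A$ with $\mu(\I)<A<A_\infty$. The area of $\{b_\xi=t\}$ is lower semi-continuous in $\xi$ by Lemma~\ref{lem:vague}, and increases to $A_\infty$ with $t$ by Corollary~\ref{cor:area}. As $\I$ is compact, there is $t_0$ such that $\Area\{b_\xi=t_0\}>A$ for all $\xi$. Then
\[
\cov(h)\geq\vol\{b_\xi<h(\xi)\}\geq A(h(\xi)-t_0)
\]
for every $\xi$, so that
\[
L_\mu(h)\geq(A-\mu(\I))\sup h-At_0~.
\]

Let $(h_n)$ be a minimizing sequence. Replacing $h_n$ by the support function of $K_{h_n}$ does not increase $L_\mu$, so we may assume that $-D\leq h_n\leq C$ for some $C$. By Lemma~\ref{lem:reg} we may also assume that $u_{h_n}\to u$, where $u\geq T-C$ has the same domain as the $u_{h_n}$. Set
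\[
h(\xi)=\inf_{\dom u}(b_\xi-u)~.
\]
This function is upper semi-continuous. It satisfies $h\geq\limsup h_n$, and $h\leq C$ because $b_\xi=T$ at some point. So $h\in\F$, and $u_h\geq u$. By Fatou's lemma,
\[
\cov(h)\leq\vol\{u<0\}\leq\liminf\cov(h_n)~,\qquad\int h\,\dd\mu\geq\limsup\int h_n\,\dd\mu~.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:euler}
Let $h$ minimize $L_\mu$. If $M$ has a big bang, or if $K_h\cap\Sigma=\emptyset$, then $\mu$ is an area measure of $K_h$.
\end{lemma}

\begin{proof}
Let $\phi$ be continuous on $\I$. For $\epsilon>0$, let $\mu_\epsilon$ be an area measure adapted to $h+\epsilon\phi$. By minimality and Lemma~\ref{lem:subgradient},
\[
\epsilon\int\phi\,\dd\mu\leq\cov(h+\epsilon\phi)-\cov(h)\leq\epsilon\int\phi\,\dd\mu_\epsilon~.
\]
Letting $\epsilon\to0$, Lemma~\ref{lem:closed} gives an area measure $\nu$ of $K_h$ with $\int\phi\,\dd\mu\leq\int\phi\,\dd\nu$. So no continuous function strictly separates $\mu$ from the compact convex set of area measures of $K_h$. By the Hahn--Banach theorem, $\mu$ belongs to this set.
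\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence follows from Lemmas~\ref{lem:min} and~\ref{lem:euler}, and uniqueness from Theorem~\ref{thm:convex}. Conversely, let $h\in\F$, and choose $t>0$ such that $\{0<u_h<t\}$ is not empty. Proposition~\ref{prop:strict}, applied to $u_h-t$ and $u_h$, gives $\Area(\partial K_h)<\Area\{u_h=t\}\leq A_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cauchy}]
Each future normal geodesic from $\Sigma$ reaches a point whose past contains $\Sigma$. By compactness there is $t_1>0$ such that $\Sigma\subset I^-(q)$ whenever $T(q)\geq t_1$. Fix a horofunction $b$. It is finite everywhere, because the past of each of its rays is $M$. Choose $t_2$ larger than the supremum of $b$ on $\{T\leq t_1+1\}$, and put $c_0=\Area\{b=t_2\}$. As in the previous proof, $c_0<A_\infty$.

Let $c_0<\mu(\I)<A_\infty$, and let $h$ minimize $L_\mu$. Suppose that $K_h$ meets $\Sigma$. Then it contains $\{T\geq t_1\}$, so $\{u_h=1\}\subset\{T\leq t_1+1\}$. By minimality and Corollary~\ref{cor:area},
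\[
\mu(\I)\leq\cov(h+1)-\cov(h)\leq\Area\{u_h=1\}\leq c_0~,
\]
a contradiction. So $K_h\subset I^+(\Sigma)$, and its boundary is a Cauchy surface. We conclude by Lemma~\ref{lem:euler} and Theorem~\ref{thm:convex}.
\end{proof}

\subsection{Examples}\label{sec:examples}

\paragraph{Flat space-times.}
Let $\bar h_\tau$ be the support function of $\Omega_\tau$ on $\HH^d$, and put $\ell_\eta(p)=\bar h_\tau(\eta)-\langle p,\eta\rangle$. Then $\ell_{\gamma\eta}(\gamma_\tau p)=\ell_\eta(p)$ for $\gamma\in\Gamma$, and $\eta\mapsto\ell_\eta(p)$ is positive and proper for $p\in\operatorname{int}\Omega_\tau$. The cosmological time $T_c=\min_\eta\ell_\eta$ differs from $T$ by a bounded function on $M_\tau$, and is calibrated. The area of $\{T_c=t\}$ is a polynomial of degree $d$ in $t$ without constant term \cite{BF17}. So $M_\tau$ is admissible with $A_\infty=+\infty$, and it has a big bang by Corollary~\ref{cor:area}.

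Lift a sequence going to time-like infinity to $q_n=r_n+t_n\eta_n$, where $t_n=T_c(q_n)$, $r_n\in\partial\Omega_\tau$ and $\ell_{\eta_n}(r_n)=0$. By cocompactness we may assume that $\eta_n\to\eta$, and then $r_n$ is bounded. For $p\in I^-(q_n)$ we have $t_n-|q_n-p|\geq\ell_{\eta_n}(p)$, and for fixed $p$ both sides tend to $\ell_\eta(p)$. By properness, only finitely many lifts of a point of $M_\tau$ matter when computing its distance to $q_n$. So the horofunctions are, up to constants,
\[
\min_{\gamma\in\Gamma}\ell_{\gamma\eta}~,\qquad[\eta]\in\HH^d/\Gamma~.
\]
Horoconvex sets are therefore the traces on $\operatorname{int}\Omega_\tau$ of the invariant future convex sets, modulo $\Gamma_\tau$, with their usual Gauss map. The area measures agree with those of \cite{BF17}, since $\partial\Omega_\tau$ is light-like almost everywhere and carries no area.

\paragraph{Friedmann space-times.}
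Let $Y$ be a flat torus, and $g=-\dd t^2+a(t)^2g_Y$ on $(0,\infty)\times Y$, where $a(t)=t^p$ and $0<p\leq1$. This space-time is admissible, has a big bang, and $A_\infty=+\infty$. For chronologically related points,
\[
\delta\big((t,y),(t',\eta)\big)=\min_{P\geq0}\Big(\int_t^{t'}\sqrt{1+P^2/a^2}\,\dd s-P\dist(y,\eta)\Big)~.
\]
If $p>1/2$, as for the Einstein--de~Sitter universe ($p=2/3$), the horofunctions are, up to constants,
\[
t+\max_{P\geq0}\Big(P\dist(y,\eta)-\int_t^\infty\big(\sqrt{1+P^2/a^2}-1\big)\dd s\Big)~,\qquad\eta\in Y~,
\]
so $\I=Y$. If $p\leq1/2$, the only horofunction is $t$.

Now take $p=1/2$ and modify $a$ on a compact interval so that it is no longer monotone. The only horofunction is still $t$, and two different sets $\{t\geq\mathrm{const}\}$ have the same area measure. All the hypotheses of Theorem~\ref{thm:main} hold except the energy condition.

\section{Asymptotically Milne space-times}\label{sec:4}

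Let $M$ be as in Theorem~\ref{thm:milne}. For $\sigma$ large the slices are space-like Cauchy surfaces of positive mean curvature, and their areas tend to infinity. So $M$ has finite age, $A_\infty=+\infty$, and $M$ is not eventually static. The metric $\hat g=e^{-2\sigma}g$ converges to a product with compact fiber, so there is no horizon. Future completeness is part of the next lemma, and $M$ is admissible.

For $\sigma$ large, a future time-like direction at $(\sigma,y)$ is determined by the component $w\in T_yY$ of its $\hat g$-unit vector.

\begin{lemma}\label{lem:geodesic}
For $s$ large, the geodesic with initial data $(s,y,w)$ is future complete and has a limit position $\Xi(s,y,w)\in Y$. Its position $y(\sigma)$ satisfies
\begin{equation}\label{eq:tail}
\dist(y(\sigma),\Xi(s,y,w))\leq C(1+|w|)e^{-\alpha(\sigma-s)}
\end{equation}
for some constants $C,\alpha>0$. The map $\Xi$ is $C^4$. As $s\to\infty$, $\Xi(s+\cdot,\cdot,\cdot)$ converges in $C^4$ on compact sets to the corresponding map for $M_0$,
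\[
\Xi_0(y,w)=\exp_y\big(\operatorname{arcsinh}(|w|)\,w/|w|\big)~.
\]
\end{lemma}

The proof is given in Appendix~\ref{app}.

\subsection{The Gauss map}

\begin{lemma}\label{lem:unique}
There are $r,\sigma_1>0$ such that, if $\sigma>\sigma_1$ and $\dist(y,\xi)<r$, then at most one future complete maximizing time-like geodesic from $(\sigma,y)$ has limit position $\xi$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:geodesic} there is $\epsilon>0$ such that $\Xi(\sigma,y,\cdot)$ is injective on $\{|w|<\epsilon\}$ for all $y$ and all large $\sigma$. So if the statement fails, there are complete maximizing geodesics $c_n$ with data $(\sigma_n,y_n,w_n)$ such that $\sigma_n\to\infty$, $y_n\to y$, $|w_n|\geq\epsilon$ and $\Xi(\sigma_n,y_n,w_n)\to y$.

After translating by $\sigma_n$ and rescaling, the metrics converge to that of $M_0$. The $c_n$ subconverge to a causal geodesic $c$ of $M_0$, whose projection to $Y$ is a non-constant geodesic. If $c$ is time-like, this projection returns to $y$ in the limit. If $c$ is light-like, it has infinite length. In both cases some compact piece of $c$ has a non-minimizing projection. Replace this projection by a shorter path, traveled at proportional speed. We obtain a strictly longer time-like curve with the same end-points. This persists under small perturbations of the metric and of the end-points, so $c_n$ is not maximizing for $n$ large.
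\end{proof}

\begin{proof}[Proof of items 1 and 2 of Theorem~\ref{thm:milne}]
Let $b$ and $b'$ be horofunctions, obtained from two sequences whose positions in $Y$ converge to the same point $\xi$. They are finite. By Lemma~\ref{lem:reg} and \eqref{eq:tail}, every point is the origin of a ray of $b$, and of a ray of $b'$, with limit position $\xi$. By Lemma~\ref{lem:unique}, $\nabla b=\nabla b'$ almost everywhere on the connected set $W=\{\sigma>\sigma_1,\ \dist(y,\xi)<r\}$. So $b'=b+\kappa$ on $W$ for some constant $\kappa$.

Let $x\in M$, and let $c$ be a ray of $b$ from $x$ with limit position $\xi$. It enters $W$, so for $s$ large
\[
b'(x)\leq b'(c(s))-s=b(c(s))+\kappa-s=b(x)+\kappa~.
\]
By symmetry $b'=b+\kappa$ everywhere, and $\kappa=0$ since both functions have minimum $0$ on $\Sigma$.

Thus $b_q$ has a limit $b_\xi$ when $\sigma(q)\to\infty$ and $y(q)\to\xi$. This defines a continuous surjection $Y\to\I$. It is injective, because $\xi$ is the limit position of the only ray from a point where $b_\xi$ is differentiable.

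Let $K$ be horoconvex, let $\partial K$ have a tangent plane at $x$, and let $\xi\in\G(x)$. By \eqref{eq:support}, every ray of $b_\xi$ from $x$ is normal to $\partial K$. So $\xi$ is the limit position of the normal geodesic. This proves item~1. Item~2 follows from Theorem~\ref{thm:cauchy} and Proposition~\ref{prop:intrinsic}.
\end{proof}

\subsection{Regular solutions}

For a $C^1$ space-like Cauchy surface $S$, let $G_S:S\to Y$ be the limit position of the normal geodesic. The following is an analogue of Hadamard's convexity theorem.

\begin{lemma}\label{lem:hadamard}
If $G_S$ is injective, then $S$ is caustic-free.
\end{lemma}

\begin{proof}
Let $x\in S$ and $\xi=G_S(x)$. Let $x'$ be a minimum point of $b_\xi$ on $S$. A ray of $b_\xi$ from $x'$ with limit position $\xi$ realizes the distance from $S$, so it is normal to $S$. Hence $G_S(x')=\xi$, and $x'=x$.
\end{proof}

\begin{proof}[Proof of item 3 of Theorem~\ref{thm:milne}]
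We look for $S_s$ as a graph $\{\sigma=s+\rho(y)\}$. Let $J$ be the density of $G_{S_s}^*(f\,\dd V_Y)$ with respect to the area induced by $\hat g$. The condition $\dd A=e^{ds}G_{S_s}^*(f\,\dd V_Y)$ reads
\begin{equation}\label{eq:MA}
\log J(s+\rho,y,\nabla\rho,\nabla^2\rho)-d\cdot\rho=0~.
\end{equation}
By Lemma~\ref{lem:geodesic}, $J(s+\cdot,\cdot,\cdot,\cdot)$ converges in $C^3$, on compact subsets of $\{|\nabla\rho|<1\}$, to the corresponding function $J_0$ for $M_0$. In $M_0$ the map $G_S$ is the classical Gauss map. So $J_0$ does not depend on its first variable, and is the product of a positive function of $(y,\nabla\rho)$ with
\[
\det\big(\nabla^2\rho+g_Y-\nabla\rho\otimes\nabla\rho\big)~,
\]
where the matrix is a positive multiple of the second fundamental form.

By \cite{OS83}, see also \cite{BF17}, the limit equation has a smooth solution $\rho_0$. Its graph is space-like, has positive definite second fundamental form, and its Gauss map is a diffeomorphism. The linearized equation at $\rho_0$ is elliptic, with zeroth order coefficient $-d$. By the maximum principle and Schauder theory, it is an isomorphism from $C^{2,1/2}(Y)$ to $C^{0,1/2}(Y)$.

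Near $\rho_0$, the left-hand side of \eqref{eq:MA} converges to that of the limit equation in the $C^1$ topology of maps between these spaces, and its derivative in $s$ tends to $0$. For $s$ large, the implicit function theorem gives solutions $\rho_s$, of class $C^1$ in $s$, such that $\rho_s\to\rho_0$ and $\partial_s\rho_s\to0$ in $C^{2,1/2}$. They are $C^4$ by Schauder theory. The maps $G_{S_s}$ converge in $C^1$ to a diffeomorphism, so they are diffeomorphisms for $s$ large. By Lemma~\ref{lem:hadamard} and item~1, $S_s$ is the caustic-free Cauchy surface with area measure $e^{ds}f\,\dd V_Y$. Finally $\partial_s(s+\rho_s)\geq1/2$ for $s$ large, so these surfaces foliate the far future.
\end{proof}

\appendix

\section{Limit position of geodesics}\label{app}

We prove Lemma~\ref{lem:geodesic}. Fix $0<\alpha<\min(\alpha_0,1)$. In $M_0$, the vector $e^\sigma w$ is parallel along the projection of a geodesic. So by \eqref{eq:milne}, the geodesic equation of $M$ with parameter $\sigma$ has the form
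\[
y'=\frac{w}{\sqrt{1+|w|^2}}+E_1~,\qquad\nabla_\sigma w=-w+E_2~.
\]
Here $|E_1|+|E_2|\leq Ce^{-\alpha_0\sigma}(1+|w|)$, and for bounded $w$ the derivatives of $E_1,E_2$ up to order four are $O(e^{-\alpha_0\sigma})$. Gr\"onwall's lemma gives
\[
|w(\sigma)|\leq C(1+|w(s)|)e^{-\alpha(\sigma-s)}~.
\]
This implies that $y$ converges, with the estimate \eqref{eq:tail}. It also shows that the proper time grows like $e^\sigma$, so the geodesic is complete. For $E_1=E_2=0$, integration gives $\Xi_0$.

On a time interval of fixed length starting near $s$, the flow is $C^4$ and converges in $C^4$ to that of $M_0$ as $s\to\infty$. Since $\Xi$ is constant along geodesics, it remains to study $\Xi(s,\cdot,\cdot)$ for $|w|$ small. The curve $y(\sigma)$ then stays in one chart, where the system reads
\[
y'=w+F_1~,\qquad w'=-w+F_2~.
\]
Each $F_j$ is the sum of $E_j$ and of a smooth function of $(y,w)$ which vanishes to second order at $w=0$.

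Consider the Banach space of continuous pairs $(y,w)$ on $[s,\infty)$ such that $y$ and $e^{\alpha(\sigma-s)}w$ are bounded. As $\alpha<1$, variation of constants turns the system into a fixed point equation in this space. Its non-linear part is $C^4$, because $\alpha<\alpha_0$ and the remaining terms are quadratic in $w$. Its derivative is small when $w$ is small and $s$ is large. After translation by $s$, it converges in $C^4$ to the non-linear part for $M_0$. By the implicit function theorem the solution depends in a $C^4$ way on the initial data, and converges in $C^4$ as $s\to\infty$. The same then holds for
\[
\Xi=y(s)+\int_s^\infty(w+F_1)\,\dd\sigma~.
\]

\end{document}
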